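\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hy}{\mathbf H_\C^n}
\newcommand{\hgt}{\mathfrak h}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ol}{\mathcal O_\ell}

\title{Growth of covolumes of nonuniform lattices in $\PU(n,1)$\\ without arithmeticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

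\begin{document}
\maketitle

\begin{abstract}
We prove that for large $n$ every nonuniform lattice in $\PU(n,1)$, arithmetic or not, has covolume at least $\exp(n^{8/7})$. If the Galois conjugates of the lattice have bounded real rank, the bound improves to $\exp(cn^2)$, which is optimal up to a logarithm in the exponent. We also show that for $n\ge2$ every nonuniform lattice comes from a family of abelian varieties. The main new tool is a Bochner formula that strongly constrains variations of Hodge structure of small rank on ball quotients of large dimension.
\end{abstract}

\section{Introduction}

How small can a finite-volume quotient of complex hyperbolic space $\Hy$ be when $n$ is large? For noncompact arithmetic quotients the answer is known. Emery and Stover \cite{ES} computed the minimal covolume in every dimension, and its logarithm is $(\frac12+o(1))n^2\log n$. Their computation rests on Prasad's volume formula, which has no analogue for nonarithmetic lattices. Such lattices exist for $n=2,3$, and whether they exist for larger $n$ is a well-known open problem.

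The published bounds that do not use arithmeticity are far weaker. Give $\Hy$ holomorphic sectional curvature $-1$. For noncompact manifolds with a smooth toroidal compactification, Bakker and Tsimerman \cite{BT}, following Parker \cite{Pa} and Hwang \cite{Hw}, obtain volume at least $2^n/n$ per cusp. The bound of Adeboye and Wei \cite{AW} for orbifolds tends to $0$. Emery and Stover end their paper by asking about the gap between bounds of this kind and the arithmetic ones. Our main result goes beyond every rate of the form $C^n$ or $(n!)^C$.

\begin{thm}\label{thm:main}
There is an $n_0$ such that, for $n\ge n_0$, every nonuniform lattice $\Gamma<\PU(n,1)$ satisfies
\[
\vol(\Gamma\backslash\Hy)\ge\exp(n^{8/7})\qquad\text{and}\qquad|\chi(\Gamma)|\ge\exp(n^{8/7}).
\]
\end{thm}

Here $\chi$ is the Euler--Poincar\'e characteristic, and $\Gamma$ may have torsion. Together with Wang's finiteness theorem \cite{Wa}, this gives finiteness across all dimensions.

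\begin{cor}
For each $C$, the groups $\PU(n,1)$, $n\ge2$, contain altogether only finitely many conjugacy classes of nonuniform lattices of covolume at most $C$. The same holds with $|\chi|$ in place of the covolume.
\end{cor}

To state our other results, replace $\Gamma$ by its preimage in $\SU(n,1)$ and put $N=n+1$. We say that $\Gamma$ is of \emph{abelian type} if the following two conditions hold.
\begin{enumerate}
\item[(i)] After conjugation in $\GL_N(\C)$, we have $\Gamma\subset\SL_N(\Ol)$ for a number field $\ell\subset\C$.
\item[(ii)] For each embedding $\sigma:\ell\to\C$, the conjugate $\Gamma^\sigma$ lies in a group $\SU(p_\sigma,q_\sigma)$, and there is an equivariant holomorphic map from $\Hy$ to the symmetric domain of this group, with one of its two complex structures.
\end{enumerate}
We call $\min(p_\sigma,q_\sigma)$ the \emph{real rank} of the conjugate. Arithmetic lattices are of abelian type, and so are the Deligne--Mostow lattices \cite{CW}.

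\begin{thm}\label{thm:abelian}
For $n\ge2$, every nonuniform lattice in $\SU(n,1)$ is of abelian type. If one of the abelian varieties in the toroidal boundary of a finite cover is isogenous to a power of an elliptic curve, then every conjugate has real rank one.
\end{thm}

Baldi--Ullmo \cite{BU} and Bader--Fisher--Miller--Stover \cite{BFMS} showed that (i) holds and that the conjugates underlie variations of Hodge structure. What we add is that these variations have weight one. In particular Simpson's motivicity conjecture \cite{Si} holds for the standard representation of a nonuniform lattice (Remark~\ref{rmk:motivic}).

\begin{thm}\label{thm:rank}
The conclusion of Theorem~\ref{thm:main} holds for all lattices of abelian type, uniform or not. Moreover, there is an absolute constant $c>0$ such that, for $n\ge n_0(r)$, a lattice of abelian type whose conjugates all have real rank at most $r$ has covolume at least $\exp(cn^2)$.
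\end{thm}

The proof compares two counts. If the covolume is small, a spectral gap produces many elements of $\Gamma$ of moderate length whose rotational parts are far apart (\S\ref{sec:proofs}). On the other hand, a determinant argument in the style of Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB} shows that there cannot be many such integral matrices if, at all archimedean places, they have few large singular values (\S\ref{sec:count}). The difficulty is to control the places $\sigma\neq\mathrm{id}$, where the real rank may be as large as $n/2$. The sum of the Lyapunov exponents there is a Toledo invariant \cite{KM}, and the Milnor--Wood inequality \cite{KoM} allows it to be of order $n$. In \S\ref{sec:hodge} we get the bound we need from a Bochner formula, one order higher than that of Siu \cite{Siu}. Heights of Galois conjugates play a related role, for arithmetic lattices in fixed dimension, in \cite{FHR}.

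\section{Galois conjugates of lattices in $\SU(n,1)$}

\subsection{Hodge norms and heights}

From now on $\Hy$ has holomorphic sectional curvature $-4$, and $M=\Gamma\backslash\Hy$. This only decreases the volume, and $|\chi(\Gamma)|=(n+1)!\,\pi^{-n}\vol(M)$. So it suffices to bound $\vol(M)$. A \emph{random point} of $M$ is distributed by the normalized volume. We write $\|\cdot\|$ for operator norms and $|\cdot|$ for Hilbert--Schmidt norms, and $a\ll b$ means $a\le Cb$ with $C$ absolute.

Let $\Gamma$ be of abelian type, let $V=\C^N$, and fix $\sigma$. Condition (ii) gives an orthogonal splitting $V=S_x\oplus Q_x$ into definite subspaces of opposite signs, with $S_x$ holomorphic in $x\in\Hy$. For $\sigma=\mathrm{id}$ we take $S_x$ to be the negative line $x$. Changing the sign of the form on the negative summand gives the Hodge norm $\|\cdot\|_x^\sigma$. The flat connection is $\nabla+\theta+\theta^*$, where $\nabla$ is unitary and preserves the splitting, and $\theta$ is a closed holomorphic $1$-form with values in $\mathrm{Hom}(S,Q)$. The Schwarz--Pick lemma gives
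\begin{equation}\label{eq:schwarz}
\|\theta(\xi)\|\le|\xi|,\qquad\text{hence}\qquad\|v\|_y^\sigma\le e^{d(x,y)}\|v\|_x^\sigma .
\end{equation}
By Cauchy's estimates, all covariant derivatives of $\theta$ are bounded.

Let $s_1^\sigma(x,y)\ge\dots\ge s_N^\sigma(x,y)$ be the logarithms of the singular values of the identity map $(V,\|\cdot\|^\sigma_y)\to(V,\|\cdot\|_x^\sigma)$. They are symmetric about $0$, and at most $\min(p_\sigma,q_\sigma)$ of them are positive. Put $s_0=10^{-3}\log N$ and define the \emph{height}
\[
\hgt(x,y)=\frac1{[\ell:\mathbb Q]}\sum_\sigma\sum_{i=1}^N\big(s_i^\sigma(x,y)-s_0\big)_+ .
\]

\subsection{The proof of Theorem~\ref{thm:abelian}}

Let $\Gamma$ be nonuniform, and let $\Gamma_0$ be a torsion-free normal subgroup of finite index with unipotent cusp groups. We use the following known facts; see \cite[\S7]{BFMS}, \cite[\S4]{BU} and \cite[Prop.~2.5]{HuZ}. One has $H^1(\Gamma_0,\mathfrak{sl}_N)=0$ \cite{GR}. Hence the standard representation of $\Gamma_0$ is integral \cite{EG}, and each of its conjugates underlies a polarized complex variation of Hodge structure \cite{Si,Mo}. Integrality passes to $\Gamma$ by summing lattices and enlarging $\ell$. On an irreducible local system the Hodge decomposition is unique up to a shift of indices \cite[Prop.~1.13]{De}, so it is equivariant under all of $\Gamma$, as is the polarization. It remains to show that only two adjacent Hodge indices occur. The argument is modelled on the theory of unipotent variations \cite{HZ}.

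Fix $\sigma$ and a cusp, with Siegel coordinates $(\tau,z)\in\C\times\C^{n-1}$ in which the center of the cusp group is generated by $\tau\mapsto\tau+1$. The cusp group acts on $z$ by a lattice $\Lambda$ of translations; let $\gamma_t$ be a lift of $t\in\Lambda$. The logarithm $\mathsf N$ of the monodromy of the central generator has rank one and square zero. Its weight filtration $W_{-1}=\operatorname{im}\mathsf N\subset W_0=\ker\mathsf N\subset V$ has graded pieces $\Gr_{-1},\Gr_0,\Gr_1$ of dimensions $1,n-1,1$, on which the cusp group acts trivially. If $e_0$ spans $\Gr_1$, the vectors $j_\sigma(t)=(\gamma_t^\sigma-1)e_0$ span $\Gr_0$. These statements are clear for $\sigma=\mathrm{id}$, and are preserved by Galois conjugation.

We apply Schmid's theorems \cite{Sc}, which hold for real variations with unipotent monodromy, to $V\oplus\overline V$. They show that $e^{-\tau\mathsf N}F^\bullet(\tau,z)$ converges, as $\operatorname{Im}\tau\to\infty$, to a filtration $F^\bullet(z)$ which is holomorphic and horizontal in $z$. They also show that $(F^\bullet(z),W)$ is a mixed Hodge structure polarized by $\mathsf N$. The filtration induced on $\Gr_0$ is a horizontal map from $\C^{n-1}$ to a period domain, so it is constant. Let $a$ be the Hodge index of $\Gr_1$; that of $\Gr_{-1}$ is then $a-1$.

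Lift $e_0$ to $e(z)\in F^a(z)$. Modulo $W_{-1}$ and $F^a\Gr_0$, this is a well-defined holomorphic function of $z$, and
\begin{equation}\label{eq:period}
e(z+t)-e(z)=j_\sigma(t).
\end{equation}
By horizontality the derivatives of $e$ lie in $F^{a-1}\Gr_0$. Hence every $j_\sigma(t)$ lies there, and $F^{a-1}\Gr_0=\Gr_0$. Thus all Hodge indices of $V$ are at least $a-1$. The same argument for the dual variation shows that all are at most $a$. So $\Gamma$ is of abelian type.

Now suppose that $\C^{n-1}/\Lambda$ is isogenous to a power of an elliptic curve. Extend $j_\sigma$ linearly to $\Lambda\otimes\C=\C^2\otimes\C^{n-1}$. The kernel of $j_{\mathrm{id}}$, which is that of the natural map to $\C^{n-1}$, has the form $L\otimes\C^{n-1}$ for a line $L\ne\overline L$. Extending $\sigma$ to $\C$, the kernel of $j_\sigma$ is $\sigma L\otimes\C^{n-1}$. Replacing $\sigma$ by $\bar\sigma$ if necessary, we may assume $\sigma L\ne L$. By \eqref{eq:period} the derivative of $e$ is periodic, hence constant. So the surjection $\Lambda\otimes\C\to\Gr_0/F^a\Gr_0$ also kills $L\otimes\C^{n-1}$, and is therefore zero. Thus the Hodge index $a-1$ has multiplicity one. \qed

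\begin{rmk}\label{rmk:motivic}
Take $\ell$ totally imaginary. By Zariski density, no conjugate of $V$ is isomorphic to its dual, which is its complex conjugate. We may therefore assign the types $(1,0)$ and $(0,1)$ compatibly with isomorphisms and with complex conjugation. Then $\Ol^N$ is an integral variation of weight one on which every flat bilinear form has type $(1,1)$. A rational alternating form close to a real polarization is thus a polarization. So $V$ is a direct factor of the first cohomology of an abelian scheme over $\Gamma_0\backslash\Hy$.
\end{rmk}

\section{Growth of the Hodge norm}\label{sec:hodge}

In the rest of the paper $\Gamma$ is of abelian type and $n$ is large. In this section we fix $\sigma$.

\subsection{A Bochner formula}

In a unitary frame write $\theta(\xi)=\xi_i\theta_i$, with summation over repeated indices, and let $\eta_{ik}=\nabla_i\theta_k=\eta_{ki}$. Put
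\[
\tau_{ijk}=\theta_i\theta_j^*\theta_k+\theta_k\theta_j^*\theta_i .
\]
Flatness says that the curvature of $\nabla$ is $-[\theta,\theta^*]$. Since $\nabla_{\bar j}\theta_k=0$, we get
\begin{equation}\label{eq:ricci}
\nabla_{\bar j}\eta_{ik}=\tau_{ijk}-\delta_{ij}\theta_k-\delta_{kj}\theta_i .
\end{equation}
The last two terms are the curvature of $\Hy$. One can check their normalization on $\sigma=\mathrm{id}$, where $\eta=0$.

For an endomorphism $\alpha$ of $S$, let $B_\alpha=\theta_k\alpha\theta_k^*$. Put $A=\theta_k^*\theta_k$ and $B=B_1$, so that $0\le A,B\le n$ and $\nabla_kA=\theta_i^*\eta_{ik}$. Let $\Omega$ be the self-adjoint operator on $S\otimes\C^n$ with blocks $\Omega_{jk}=\theta_k^*\theta_j$. Finally put
\[
\kappa=|A|^2+|B|^2,\qquad T=\tfrac12\sum|\tau_{ijk}|^2,\qquad\cG=\sum_k\big(|\nabla_kA|^2+|\nabla_kB|^2\big).
\]

\begin{lem}\label{lem:bochner}
Let $\alpha\ge0$ be a smooth field of endomorphisms of $S$, and let $X_j=\tr(\alpha\,\nabla_kA\,\alpha\,\Omega_{jk})$. Then
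\begin{equation}\label{eq:bochner}
\nabla_{\bar j}X_j\ge\tr(B_\alpha B_{\alpha A})+\tr(\Omega\alpha\Omega\alpha\Omega)-|B_\alpha|^2-\tr(\alpha A\alpha A)+\mathcal E,
\end{equation}
in the sense that the difference is real and nonnegative, where
\[
\mathcal E=\tr(\alpha\,\nabla_kA\,\nabla_{\bar j}\alpha\,\Omega_{jk})+\tr(\nabla_{\bar j}\alpha\,\nabla_kA\,\alpha\,\Omega_{jk}).
\]
For $\alpha=1$ one has $\nabla_{\bar j}X_j=T+\cG-\kappa$.
\end{lem}

\begin{proof}
We have $X_j=\tr(\eta_{ik}\alpha\theta_k^*\theta_j\alpha\theta_i^*)$. Differentiating $\eta_{ik}$ by \eqref{eq:ricci} gives the first four terms of \eqref{eq:bochner}, and differentiating $\alpha$ gives $\mathcal E$. Differentiating $\theta_k^*$ and $\theta_i^*$ gives
\[
\sum_k|\alpha^{1/2}\nabla_kA\,\alpha^{1/2}|^2+\sum_i|\eta_{ik}\alpha\theta_k^*|^2\ge0 .
\]
For $\alpha=1$ this last expression is $\cG$. The first two terms of \eqref{eq:bochner} then add up to $T$, and the next two to $-\kappa$.
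\end{proof}

The vector fields used below are bounded and have bounded divergence. Since $M$ is complete and of finite volume, their divergences have mean zero. So the mean of $T$, which has degree six in $\theta$, is at most that of $\kappa$, which has degree four. If $\theta$ is large, the $\theta_i$ must therefore nearly satisfy anticommutation relations. We show next that this is impossible in small dimension.

\subsection{A matrix inequality}

Dimension bounds for approximate Clifford relations appear in \cite{RV}. The proof of the following lemma adapts the idea of Nayak's bound for random access codes \cite{Na}.

\begin{lem}\label{lem:matrix}
Let $Y,Y',Y''$ be independent copies of a random Hermitian $N\times N$ matrix with $\|Y\|\le1$ whose law is invariant under $Y\mapsto-Y$. Put $K=i[Y,Y']$, $a=\E|K|^2$ and $b=\E|[Y'',K]|^2$. If $a\ge1$, then $a^2\ll N(\log N)^6\,b$.
\end{lem}

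\begin{proof}
We have $\|K\|\le2$. By dyadic decomposition there is a $\mu\ge1/N$ such that the eigenvalues of $K$ of modulus in $(\mu,2\mu]$ contribute $\gg a/\log N$ to $a$. Let $f$ be the odd function equal to $0$ on $[0,\mu/2]$, to $\mu$ on $[\mu,\infty)$, and affine in between. Put $X=f(K)$ and $\nu=\E\tr XK$, so that $\nu\gg a/\log N$. Then
\[
\|X\|\le\mu,\qquad|X|^2\le\tr XK,\qquad|[Y'',X]|\le2|[Y'',K]|,
\]
and the trace norm of $X$ is at most $(2/\mu)\tr XK$.

Let $U_s=e^{isY}$. Since $U_sKU_s^*$ is the derivative of $U_sY'U_s^*$, its average $\bar K$ over $s\in[0,8/\mu]$ has $\|\bar K\|\le\mu/4$. Hence $\E\tr X(K-\bar K)\ge\nu/2$. By Cauchy--Schwarz there is an $s\in[0,8/\mu]$ with
\[
D:=\E|U_sXU_s^*-X|^2\ge\nu^2/4a .
\]
Also $D\le4\nu$ and $D\le4\mu^2N$.

Take $m$ independent copies $(U_j,X_j)$ of $(U_s,X)$ and independent signs $\epsilon_j$. Let $U$ be the ordered product of those $U_j$ with $\epsilon_j=1$, and put $d_j=|UX_jU^*-X_j|$. The expectation $P$ of conjugation by one random factor is a self-adjoint contraction, and $\E\langle X,(1-P)X\rangle\le s^2b$. Since $1-P^l\le l(1-P)$, the product of the factors before the $j$th moves $X_j$ by at most $2ms^2b$ in mean square. The same holds for the factors after it.

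Suppose that $2ms^2b\le D/64$. By the triangle inequality, the mean of $d_j^2$ is at least $9D/16$ given $\epsilon_j=1$, and at most $D/16$ given $\epsilon_j=-1$. Thus $\E\,\epsilon_jd_j^2\ge D/4$. On the $N^2$-dimensional space of matrices consider the self-adjoint operators $O_j:Z\mapsto X_jZX_j$ and the unit vector $\psi=U/\sqrt N$. We have $\langle O_j\psi,\psi\rangle=(|X_j|^2-d_j^2/2)/N$, so
\[
\E\langle-\epsilon_jO_j\psi,\psi\rangle\ge D/8N,\qquad\E\langle O_j^2\psi,\psi\rangle\le\mu^2\nu/N .
\]
The matrix Laplace transform bound \cite[\S\S3--4]{Tr} states that, for fixed $O_j$, the mean over the signs of $\tr\exp(-\lambda\sum\epsilon_jO_j-\frac{\lambda^2}2\sum O_j^2)$ is at most $N^2$. By Jensen's inequality,
\[
\frac mN\Big(\frac{\lambda D}8-\frac{\lambda^2\mu^2\nu}2\Big)\le2\log N .
\]
Taking $\lambda=D/8\mu^2\nu$ gives $m\le m_*:=256\,\mu^2\nu N\log N/D^2$.

Now $m_*\ge1$, and our supposition must fail for $m=\lfloor m_*\rfloor+1$. Hence $b\gg D\mu^2/m_*\gg D^3/(\nu N\log N)\gg a^2/(N\log^6N)$.
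\end{proof}

\subsection{Large eigenvalues of $A$ and $B$}

In this subsection $\E$ is the mean over $M$. Put $\omega=\kappa+n^2$ and $L=n^2\log^6n$.

\begin{lem}\label{lem:moments}
We have $\E\,\omega^3\ll L^3$ and $\E\,\omega\cG\ll L^2$.
\end{lem}

\begin{proof}
At each point apply Lemma~\ref{lem:matrix} to $Y=\theta(\xi)+\theta(\xi)^*$, with $\xi$ uniform on the unit sphere. Since $\theta_i\theta_j=0$, one finds $a=2\kappa/n^2$ and $b\ll T/n^3$. Therefore
\begin{equation}\label{eq:pointwise}
\omega^2\ll LT+n^4 .
\end{equation}
Let $X$ be the field of Lemma~\ref{lem:bochner} for $\alpha=1$. By \eqref{eq:schwarz}, $\sum|X_j|^2\le\cG\tr B\le\cG\sqrt{N\kappa}$. Also $\sum|\nabla_{\bar j}\kappa|^2\le4\kappa\cG$. Hence
\[
|X_j\nabla_{\bar j}\omega|\le2N^{1/4}\kappa^{3/4}\cG\le\omega\cG/2 .
\]
The divergence of $\omega X$ has mean zero, so $\E\,\omega(T+\cG/2)\le\E\,\omega^2$. With \eqref{eq:pointwise} this gives $\E\,\omega^3\ll L\,\E\,\omega^2$, and both claims follow from H\"older's inequality.
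\end{proof}

\begin{prop}\label{prop:top}
Let $t=n^{0.85}$. Then $\E\tr(A-2t)_+\le3N$ and $\E\tr(B-2t)_+\le3N$.
\end{prop}

\begin{proof}
Passing to the dual variation exchanges $A$ and $B$, so we treat $A$. Let $0\le\beta\le1$ be a smooth function, equal to $0$ on $[0,t]$ and to $1$ on $[2t,\infty)$, with $|\beta'|\le2/t$. We also write $\beta$ for $\beta(A)$, and apply Lemma~\ref{lem:bochner} with $\alpha=\beta A^{-1/2}$. Let $m=\tr B_\beta=\tr\beta A$, which is at least $\tr(A-2t)_+$.

Let $v_a$ be an orthonormal eigenbasis of $A$, with eigenvalues $A_a$, and put $B_a=\theta_kv_av_a^*\theta_k^*\ge0$. Symmetrizing in $a$ and $b$ gives
\[
\tr(B_\alpha B_{\alpha A})=\sum_{a,b}\beta(A_a)\beta(A_b)\sqrt{A_b/A_a}\,\tr(B_aB_b)\ge|B_\beta|^2 .
\]
Moreover $|B_\alpha|^2\le|B_\beta|^2/t$ and $\tr(\alpha A\alpha A)\le m$.

Let $\Pi$ be the spectral projector of $A$ for $[t,\infty)$. Its rank $p$ is at most $\kappa/t^2$. A vector in the image of $\Pi\otimes1$ has the form $x=\sum v_a\otimes\xi^a$, with $p$ terms, and $(\Omega x)_j=\sum_a\theta(\bar\xi^a)^*\theta_jv_a$. From \eqref{eq:schwarz} and $\sum|\xi^a|\le\sqrt p\,|x|$ we get
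\[
\|\Omega\Pi\|\le\sqrt{pn},\qquad\|\Pi\Omega\Pi\|\le p .
\]
Also $B_a\le1$ by \eqref{eq:schwarz}, so $\|B_\Pi\|\le p$. Since $\tr(\alpha\Omega^2)=\tr(B_\alpha B)$,
\[
|\tr(\Omega\alpha\Omega\alpha\Omega)|\le pt^{-1/2}\tr(B_\alpha B)\le pt^{-1}\sqrt\kappa\,|B_\beta|\le\tfrac14|B_\beta|^2+\kappa^3t^{-6}.
\]

It remains to bound $\mathcal E$. The function defining $\alpha$ has Lipschitz constant $\ll t^{-3/2}$, so $\sum|\nabla_{\bar j}\alpha|^2\ll t^{-3}\cG$. The first term of $\mathcal E$ is therefore $\ll t^{-3/2}\cG\,\|\Omega\alpha\|$. The second term is the trace of the product of $\nabla_kA\,\alpha\theta_k^*$ and $\theta_j\nabla_{\bar j}\alpha$, so it is $\ll t^{-3/2}\cG\,\|B_{\alpha^2}\|^{1/2}\|B\|^{1/2}$. In total
\[
|\mathcal E|\ll t^{-2}\sqrt{pn}\,\cG\le t^{-3}\sqrt{n\kappa}\,\cG\le t^{-3}n^{-1/2}\omega\cG .
\]
By Lemma~\ref{lem:moments}, $\E|\mathcal E|\le n^{0.95+o(1)}$ and $\E\kappa^3t^{-6}\le n^{0.9+o(1)}$. Taking the mean of \eqref{eq:bochner} gives $\frac12\E|B_\beta|^2\le\E m+N$. Since $|B_\beta|^2\ge m^2/N$, we conclude that $\E m\le3N$.
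\end{proof}

\subsection{Heights along Brownian paths}

Let $x$ be a random point of a fundamental domain, and let $x_u$ be Brownian motion on $\Hy$ started at $x$, with generator the Laplacian $\Delta$. The image of $x_u$ in $M$ is again a random point. Since $\Delta\log\cosh d(x,\cdot)=2n$,
\begin{equation}\label{eq:drift}
\E\,d(x,x_u)\le2nu+1 .
\end{equation}

\begin{prop}\label{prop:height}
For $R=n^{0.15}$ we have $\E\,\hgt(x,x_{R/n})\ll R$.
\end{prop}

\begin{proof}
Put $c=1000$ and $\phi(s)=c^{-1}\log(1+e^{cs}/N)$. Then $\phi(s)\ge(s-s_0)_+$, and
\[
0\le\phi'\le\min(1,c\phi),\qquad0\le\phi''\le c\phi' .
\]
It suffices to bound the mean of $\Phi(y)=\sum_i\phi(s_i^\sigma(x,y))$ at $y=x_{R/n}$, for each $\sigma$. Note that $\Phi(x)\le1$.

The Hodge norm is a harmonic map to $\GL_N(\C)/\U(N)$, whose differential in the direction $\xi$ is represented by $Y=\theta(\xi)+\theta(\xi)^*$. On this symmetric space the Hessian of $\sum\phi(s_i)$ in the direction $Y$, written in a basis of singular vectors, is
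\[
\sum_i\phi''(s_i)|Y_{ii}|^2+\sum_{i\ne j}\big(\phi'(s_i)-\phi'(s_j)\big)\coth(s_i-s_j)|Y_{ij}|^2 .
\]
This is at most $2(c+1)\sum_i\phi'(s_i)(Y^2)_{ii}$. The sum of $Y^2$ over a real orthonormal basis is $2(A\oplus B)$. Therefore
\[
\Delta\Phi\ll\tr(A-2t)_++\tr(B-2t)_++t\Phi .
\]
By Proposition~\ref{prop:top}, $\frac d{du}\E\Phi(x_u)\ll n+t\,\E\Phi(x_u)$. Since $R/n=1/t$, the claim follows from Gronwall's lemma.
\end{proof}

\section{Counting elements of small height}\label{sec:count}

\subsection{The determinant method}

For a finite set $\cS\subset\Gamma$, let $h(k)$ be the dimension of the space of functions on $\cS$ given by forms of degree $k$ in the matrix entries. It is unchanged by a change of basis or by Galois conjugation. Given a monomial order, call a monomial \emph{standard} if it is not the leading monomial of a form vanishing on $\cS$. There are $h(k)$ standard monomials of degree $k$, and divisors of standard monomials are standard.

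\begin{prop}\label{prop:det}
Let $C_0\ge1$, $n\ge n_0(C_0)$ and $n^{1.05}\le H\le n^2$. Suppose that there are $x,y\in\Hy$ such that every $\gamma\in\cS$ has $d(x,\gamma y)\le n^2$ and $\hgt(x,\gamma y)\le C_0H/n$. Then $h(K)<e^H$ for all $K\le C_0H$.
\end{prop}

\begin{proof}
Suppose that $h(K)\ge e^H$ for some $K\le C_0H$.

\emph{Step 1: a nonzero determinant.} Using orthonormal bases adapted to $y$ and $x$, write $\gamma=\left(\begin{smallmatrix}d&b\\c&a\end{smallmatrix}\right)$ with $d$ of size $n\times n$. On $\SU(n,1)$, the pairing $\tr(\gamma'^{-1}\gamma)$ is the restriction of a Hermitian form which is positive on the entries of $d,a$ and negative on the $2n$ entries of $b,c$. Order the monomials of each degree so that those of smaller degree in $b,c$ are larger. Let $h^0(k)$ be the number of standard monomials of degree $k$ not involving $b,c$. They are linearly independent modulo the forms vanishing on $\cS$ and the ideal $(b,c)$. By duality, the span of the tensors $\gamma^{\otimes k}$ contains a subspace of dimension $h^0(k)$ annihilated by $(b,c)$, and the induced form is positive definite there. So the Hermitian matrix $(\tr(\gamma'^{-1}\gamma)^k)_{\gamma,\gamma'\in\cS}$ has rank $r\ge h^0(k)$. Hence there are $\gamma_1,\dots,\gamma_r\in\cS$ with
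\[
\delta=\det\big(\tr(\gamma_j^{-1}\gamma_i)^k\big)_{i,j\le r}\in\Ol\smallsetminus\{0\}.
\]

\emph{Step 2: choice of $k$.} Factoring standard monomials gives
\begin{equation}\label{eq:factor}
h(k)\le\sum_j\binom{2n+j-1}jh^0(k-j).
\end{equation}
Thus $\log h^0(j)\ge3H/4$ for some $j\le K$. For $g>0$ put
\[
m_g=\max_{k\le K}\big(\log h^0(k)-gk\big),\qquad w(g)=-\frac{10}g\log(1-e^{-g/4}).
\]
Let $g_1=1/4C_0$, so that $m_{g_1}\ge H/2$. Choose $g_2>g_1$ with $C_0w(g_2)<10^{-3}$. If $m_{g_2}\ge H/4$ take $g=g_2$, and otherwise take $g=g_1$. Let $k$ attain $m_g$. In the first case we use $h^0(k)\le N^{2k}$, and in the second $\log h^0(k)\le g_2k+H/4$, to get
\begin{equation}\label{eq:k}
k\ge H/(8\log N)\ \text{ if }g=g_2,\qquad k\ge H/(4g_2)\ \text{ if }g=g_1 .
\end{equation}
In both cases $k\ge n^{1.04}$. By maximality and \eqref{eq:factor},
\begin{equation}\label{eq:growth}
h(k-l)\le r\,e^{-gl}(1-e^{-g})^{-2n}\qquad(0\le l\le k).
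\end{equation}

\emph{Step 3: finite places.} Let $\epsilon=10^{-3}$, and let $p$ be a prime with $\log^2n\le p\le\epsilon k$. In an integral basis, expand
\[
\tr(\gamma_j^{-1}\gamma_i)^k=\sum_{|\alpha|=k}\frac{k!}{\alpha!}\,\gamma_i^\alpha\,({}^t\gamma_j^{-1})^\alpha ,
\]
where $\gamma^\alpha$ is a monomial in the $N^2$ entries. Let $e(\alpha)=\sum_\nu\lfloor\alpha_\nu/p\rfloor$. If $e(\alpha)\le\epsilon k/p$, then
\[
v_p(k!/\alpha!)\ge\lfloor k/p\rfloor-2e(\alpha)\ge(1-3\epsilon)k/p .
\]
A monomial with $e(\alpha)=e$ is the $p$th power of a monomial of degree $e$ times a monomial of degree $k-pe$. So the remaining terms form a matrix of rank at most $\sum_{e>\epsilon k/p}N^{2e}h(k-pe)$. This is at most $\epsilon r$ by \eqref{eq:growth}, because $N^2\le e^{gp/2}$ and $k\ge n^{1.04}$.

Expanding $\delta$ by columns, we see that it is divisible in $\Ol$ by a power of $p$ with exponent at least $(1-4\epsilon)rk/p$. The sum of $(\log p)/p$ over our primes is $(1-o(1))\log k$. Therefore
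\begin{equation}\label{eq:lower}
\frac1{[\ell:\mathbb Q]}\sum_\sigma\log|\sigma\delta|\ge(1-5\epsilon)\,rk\log k\ge1.034\,rk\log n .
\end{equation}

\emph{Step 4: infinite places.} Fix $\sigma$. Regard $v_i=(\gamma_i^\sigma)^{\otimes k}$ as an operator on $V^{\otimes k}$, with the Hodge norm at $y$ on the source and that at $x$ on the target. The indefinite form is dominated by the Hodge norms, so $|\sigma\delta|\le|v_1\wedge\dots\wedge v_r|^2$.

Decompose $V^{\otimes k}$ by Schur--Weyl duality according to partitions $\lambda$. Put $w=w(g)n$, and write $v_i=v_i'+v_i''$, where $v_i'$ is the part with $\lambda_1\le w$. On the component $\lambda$, the operator norm of $v_i$ is $\exp\sum_j\lambda_js_j$, where $s_j=s_j^\sigma(x,\gamma_iy)$. Using \eqref{eq:schwarz} for $v_i''$, we get
\[
|v_i'|^2\le N^k\exp\Big(2ks_0+2w\sum_j(s_j-s_0)_+\Big),\qquad|v_i''|^2\le N^ke^{2kn^2}.
\]
By Pieri's rule, an irreducible representation with $\lambda_1=l$ occurs in $\mathrm{Sym}^lV\otimes V^{\otimes(k-l)}$. So by \eqref{eq:growth} the $v_i''$ span a space of dimension at most
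\[
\sum_{l>w}\binom{N+l-1}l^2h(k-l)\le r\,e^{-gw/2}(1-e^{-g/4})^{-4N}\le rn^{-3}.
\]
In the expansion of $\bigwedge(v_i'+v_i'')$, the nonzero terms thus contain at most $rn^{-3}$ factors $v_i''$. Averaging over $\sigma$ gives
\[
\frac1{[\ell:\mathbb Q]}\sum_\sigma\log|\sigma\delta|\le r\big(1.002\,k\log N+2C_0w(g)H+\log4+2k/n\big).
\]
With \eqref{eq:lower} this yields $0.03\,k\log n\le2C_0w(g)H$, which contradicts \eqref{eq:k} in both cases.
\end{proof}

\subsection{Short elements at a typical point}

Write $\|\cdot\|_x$ for the operator norm given by $\|\cdot\|_x^{\mathrm{id}}$, and put $[\gamma]_x=\inf_{\lambda\in\C}\|\gamma-\lambda\|_x$. Then $[\gamma]_{x'}\le e^{2d(x,x')}[\gamma]_x$. Call $x$ \emph{thick} if $[\gamma]_x\ge n^{-30}$ for all noncentral $\gamma\in\Gamma$. The next lemma is a version of the Kazhdan--Margulis theorem that is uniform in $n$.

\begin{lem}\label{lem:thick}
A random point of $M$ is thick with probability at least $0.9$.
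\end{lem}

\begin{proof}
For matrices within $1/50$ of the identity, $\|aba^{-1}b^{-1}-1\|\le3\|a-1\|\|b-1\|$. By discreteness, the elements with $[\gamma]_x\le1/100$ therefore generate a nilpotent group.

Let $u_\infty(x)$ be the infimum of $[\gamma]_x$ over elements of infinite order. On each component of $\{u_\infty<1/100\}$, the elements with $[\gamma]_x<1/100$ of infinite order all have the same parabolic fixed point or the same axis. The gradient of the Busemann function, or of the distance to the axis, is then an invariant unit vector field of divergence at least $2n-2$. Let $\varphi$ be $-\log(100u_\infty)$ truncated to $[0,1]$, so that $|\nabla\varphi|\le2$. Integration by parts gives $(2n-2)\int\varphi^2\le4\vol(M)$. Hence $\Prob(u_\infty\le1/300)\le2/(n-1)$.

Now let $u(x)$ be the infimum of $[\gamma]_x$ over noncentral elements of finite order. Those with $[\gamma]_x\le1/100$ generate a finite group, which fixes a point $o$. They are unitary at $o$ and have their eigenvalues in a disc of radius $1/100$, so they commute, by Frobenius' lemma from the proof of Jordan's theorem. Let $x'$ be uniform on the sphere of radius $\rho=10\log n$ about $x$. We claim that, with probability at least $0.99$, all these elements satisfy
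\begin{equation}\label{eq:expand}
[\gamma]_{x'}\ge n^6[\gamma]_x .
\end{equation}

Let $e_1,\dots,e_n$ be an orthonormal basis of $o^\perp$ consisting of common eigenvectors. Subtract from $\gamma$ its eigenvalue on $o$ to get $X=\sum c_je_je_j^\dagger$, where $e^\dagger=\langle\cdot,e\rangle$. The norm of $X$ at any point is between $[\gamma]$ and $2[\gamma]$. Represent $x$ and $x'$ by vectors of norm $-1$. Using the transvection from $x$ to $o$, write $e_j=a_jz+v_j$, where the $v_j$ are orthonormal in $x^\perp$ and $z=x+\zeta$ with $\zeta\in x^\perp$, $|\zeta|\le1$. Put $b_j^2=1+|a_j|^2$, $I=\sum c_j|a_j|^2$ and $J^2=\sum|c_j|^2b_j^2$. Then $X=Izz^\dagger+Y$ with $\|Y\|_x\le4J$, so $\|X\|_x\le2|I|+4J$.

A coordinate of a random unit vector in $\C^n$ has density at most $n/\pi$, and mean square $1/n$. So with probability $1-o(1)$ we have $|\langle z,x'\rangle|\ge e^\rho/4$ and $|\langle e_j,x'\rangle|\ge e^\rho b_j/n^2$ for all $j$. In that case
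\[
\|X\|_{x'}\ge\langle Xx',Xx'\rangle^{1/2}\ge n^8J,\qquad\|X\|_{x'}\ge|\langle Xx',x'\rangle|\ge e^{2\rho}(|I|/16-4J).
\]
The first inequality proves \eqref{eq:expand} if $|I|\le128J$, and the second proves it otherwise.

Take $x$ random, and put $q=n^6$ and $p_j=\Prob(q^{-j-1}<u\le q^{-j})$. Note that $e^{2\rho}\le q^4$. For $j\ge5$, \eqref{eq:expand} gives
\begin{align*}
\Prob\big(u(x)\le q^{-j}<u(x')\big)&\ge0.99\,p_j,\\
\Prob\big(u(x')\le q^{-j}<u(x)\big)&\le0.01\,(p_{j-1}+\dots+p_{j-4}).
\end{align*}
The two probabilities are equal by symmetry. Summing over $j\ge5$ gives $\Prob(u\le n^{-30})\le4/99$.
\end{proof}

\begin{lem}\label{lem:local}
If $x$ is thick, then modulo the center fewer than $\exp(n^{1.1})$ elements $\gamma\in\Gamma$ satisfy $d(x,\gamma x)\le1$.
\end{lem}

\begin{proof}
Otherwise let $\cS$ consist of $\lceil\exp(n^{1.1})\rceil$ such elements, distinct modulo the center. By thickness, the complex lines they span make Hilbert--Schmidt angles at least $n^{-31}$. For $K=n^{64}$, the normalized tensors $\gamma^{\otimes K}$ therefore have a diagonally dominant Gram matrix, and $h(K)=\#\cS$.

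Let $H=\lfloor n^{1.06}\rfloor$. At most $(N^2(K+1))^{2H}<\#\cS$ monomials of degree $K$ involve at most $2H$ variables. So some standard monomial involves more than $2H$ variables. Its squarefree divisors show that $h(H)\ge\binom{2H}H\ge e^H$. But $\hgt(x,\gamma x)=0$ for $\gamma\in\cS$ by \eqref{eq:schwarz}. This contradicts Proposition~\ref{prop:det}.
\end{proof}

\section{Theorems~\ref{thm:main} and~\ref{thm:rank} and comparison with the arithmetic case}\label{sec:proofs}

\subsection{Holonomy of Brownian paths}

Embed $\U(n)$ in $\PU(n,1)$ by $k\mapsto\mathrm{diag}(k,1)$. Let $Y_1,\dots,Y_{2n}$ be an orthonormal basis of the horizontal space $\mathfrak p\subset\mathfrak{su}(n,1)$, normalized so that $\|Y_a\|=1$. Let $g_u$ be the diffusion on $\SU(n,1)$ started at $1$ with generator $\sum Y_a^2$. For $g=\left(\begin{smallmatrix}d&b\\c&a\end{smallmatrix}\right)\in\U(n,1)$ put $D(g)=d-bc/a=(d^*)^{-1}$. This is a contraction with at least $n-1$ singular values equal to $1$, and $D(gk)=D(g)k$.

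\begin{lem}\label{lem:noise}
We have $\E|D(g_u)-1|^2\ll nu$.
\end{lem}

\begin{proof}
Multiplying $g$ on the right by $\exp(sY_a)$ replaces $d$ by
\[
d\big(1+(\cosh s-1)\xi\xi^*+(\sinh s)z\xi^*\big),
\]
where $\xi$ is a unit vector and $z=d^{-1}b$ has $|z|<1$. The inverse of the bracket differs from $1$ by a matrix of rank one with bounded second derivative at $s=0$. So $|\sum Y_a^2\tr D|\ll n$. Now use $|D-1|^2\le2n-2\operatorname{Re}\tr D$.
\end{proof}

\begin{lem}\label{lem:gap}
Let $\mu=(\mu_1\ge\dots\ge\mu_n)$ be a highest weight of $\U(n)$ with $\sum\mu_i=0$ and $\mu_q>\mu_{q+1}$. In any unitary representation of $\PU(n,1)$, we have $-\sum Y_a^2\ge4q(n-q)$ on vectors of type $\mu$.
\end{lem}

\begin{proof}
We may assume that the representation is irreducible, with Casimir eigenvalue $c$ for the trace form. Take the noncompact positive roots to be $e_i-e_0$, and let $\rho=\rho_c+\rho_n$ be the half-sum of the positive roots. Then $-\frac12\sum Y_a^2=|\mu+\rho|^2-|\rho|^2-c$ on vectors of type $\mu$. Put $\beta=\sum_{i\le q}(e_i-e_0)$. The weight $\mu+\rho_n-\beta$ is dominant, so it occurs in the tensor product of $\mu$ with the spin representation. Parthasarathy's Dirac inequality \cite{Par} then gives $c\le|\mu+\rho-\beta|^2-|\rho|^2$. Finally,
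\[
2\langle\mu+\rho,\beta\rangle-|\beta|^2=2\sum_{i\le q}\mu_i+2q(n-q)\ge2q(n-q).\qedhere
\]
\end{proof}

\subsection{From heights to volume}

\begin{prop}\label{prop:volume}
There is an absolute constant $\epsilon>0$ with the following property. Let $C_1\ge1$, $n\ge n_0(C_1)$ and $n^{0.15}\le R\le\epsilon n$. If $\E\,\hgt(x,x_{R/n})\le C_1R$, then $\vol(M)\ge e^{\epsilon nR}$.
\end{prop}

\begin{proof}
Suppose that $\vol(M)<e^{\epsilon nR}$, and put $u=R/n$. Choose a fundamental domain and a measurable lift $x\mapsto\tilde x$ of it to $\PU(n,1)$. For a random point $x$, write
\[
\tilde xg_u=\gamma\tilde yk\quad\text{in }\PU(n,1),
\]
with $y$ in the fundamental domain, $\gamma\in\Gamma$ and $k\in\U(n)$. Then $x_u=\gamma y$. Let $(\gamma',k')$ be a second sample, independent of $(\gamma,k)$ given $(x,y)$.

Let $P_u$ be the heat kernel of $M$. Let $\mathcal A$ be the event that $x$ is thick and $P_u(x,y)\ge1/(10\vol M)$. By Lemma~\ref{lem:thick}, $\Prob(\mathcal A)\ge0.8$.

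\emph{Step 1: the heat kernel at thick points.} The heat kernel $p_u$ of $\Hy$ is radially decreasing, and $p_u(x,x)\le(4\pi u)^{-n}$. If $d(x,\gamma x)>1$, consider the ball of radius $1/4$ centered on the segment $[x,\gamma x]$ at distance $1/4$ from $\gamma x$. The value $p_u(x,\gamma x)$ is at most the mean of $p_u(x,\cdot)$ on this ball. For thick $x$, Lemma~\ref{lem:local} bounds both the overlap of these balls and the number of remaining $\gamma$. Hence
\[
P_u(x,x)\le n^{O(n)}\exp(n^{1.1})\le\exp(2n^{1.1}).
\]

\emph{Step 2: the holonomy is spread out.} Let $\mu$ be an irreducible representation of $\U(n)$, with character $\chi_\mu$. The heat kernel of the associated bundle on $M$ is $P^\mu_u(x,y)=P_u(x,y)\,\E[\mu(k)^{-1}\mid x,y]$. Therefore
\[
\E\big[1_{\mathcal A}\,\chi_\mu(k^{-1}k')\big]=\frac1{\vol M}\iint_{\mathcal A}\frac{|P_u^\mu(x,y)|^2}{P_u(x,y)}\le10\int_{x\text{ thick}}\tr P^\mu_{2u}(x,x).
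\]
Call $\mu$ \emph{good} if $\sum\mu_i=0$ and $\mu_q>\mu_{q+1}$ for some $q\in[\epsilon n,(1-\epsilon)n]$. For good $\mu$, Lemma~\ref{lem:gap} gives
\[
\tr P_{2u}^\mu(x,x)\le e^{-2\epsilon nR}\tr P_u^\mu(x,x)\le e^{-2\epsilon nR}\dim\mu\cdot P_u(x,x).
\]
So the expectation above is at most $e^{-0.9\epsilon nR}\dim\mu$.

Let $w=\lfloor\epsilon R/2\rfloor$, and define
\[
F(k)=\int_{|z|=1}|\det(1+zk)|^{2w}\,\frac{|dz|}{2\pi}.
\]
This is the character of $\bigoplus_a\mathrm{End}\,\Lambda^a(\C^n\otimes\C^w)$. Its dimension is at most $4^{nw}\le e^{0.7\epsilon nR}$, so the good constituents contribute at most $1$ to $\E[1_{\mathcal A}F(k^{-1}k')]$.

All constituents have $\sum\mu_i=0$ and $|\mu_i|\le w$, so there are at most $\binom{n+2w}{2w}$ distinct ones. They occur in $\Lambda(\C^n\otimes\C^{2w})\otimes\det^{-w}$. By Howe duality and Weyl's dimension formula for $\GL_{2w}$, each has multiplicity at most $\binom{n+2w}{2w}^{2w}$. A constituent that is not good lies, up to a twist, in a tensor product of at most $2w$ exterior powers $\Lambda^q\C^n$ with $q\notin[\epsilon n,(1-\epsilon)n]$. Since $w\le\epsilon n$, for small $\epsilon$ these constituents have total dimension at most $e^{nw/10}$. Thus
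\[
\E\big[1_{\mathcal A}F(k^{-1}k')\big]\le2e^{nw/10}.
\]

On the unit circle, $\log|\det(1+zk)|$ has mean zero and first Fourier coefficient $\frac12\tr k$. Its maximum is therefore at least $\frac12|\tr k|$. Since $\det(1+zk)^w$ is a polynomial of degree $nw$, it follows that $F(k)\ge e^{w|\tr k|}/(nw+1)$. We conclude that
\begin{equation}\label{eq:spread}
\Prob\big(\mathcal A\text{ and }|\tr k^{-1}k'|\ge n/2\big)\le2(nw+1)e^{-0.4nw}.
\end{equation}

\emph{Step 3: many elements of small height.} Let $\mathcal B$ be the event that
\[
\hgt(x,\gamma y)\le100C_1R,\qquad d(x,\gamma y)\le n^2,\qquad|D(g_u)-1|^2\le n/400 .
\]
For small $\epsilon$ we have $\Prob(\mathcal B)\ge0.9$, by the hypothesis, \eqref{eq:drift} and Lemma~\ref{lem:noise}. By \eqref{eq:spread} and Markov's inequality there is a pair $(x,y)$ such that
\[
\Prob(\mathcal B\mid x,y)\ge\tfrac12,\qquad\Prob\big(|\tr k^{-1}k'|\ge n/2\mid x,y\big)\le e^{-nw/3}.
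\]
Put $H=nw/8$, and draw $\lceil e^H\rceil$ independent samples conditioned on $(x,y)$ and on $\mathcal B$. With positive probability, every two of them satisfy $|\tr k^{-1}k'|<n/2$. Let $\cS$ be the resulting set of elements $\gamma$.

In the frames $\tilde x$ and $\tilde y$, the matrix $D(\gamma)$ is $D(g_u)k^{-1}$ up to a unit scalar. So the matrices $D(\gamma)$, $\gamma\in\cS$, have normalized Hilbert--Schmidt inner products of modulus at most $2/3$. Their $m$th tensor powers are then linearly independent for $m=\lceil3\log\lceil e^H\rceil\rceil$. The entries of $aD=ad-bc$ are quadratic forms in the entries of $\gamma$. Therefore $h(2m)\ge e^H$, with $2m\le7H$.

Finally, $n^{1.05}\le H\le n^2$, and $100C_1R\le C_0H/n$ for a constant $C_0\ge7$ depending only on $C_1$. This contradicts Proposition~\ref{prop:det}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:rank}]
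Let $\Gamma$ be of abelian type. By Theorem~\ref{thm:abelian} this includes all nonuniform lattices. Propositions~\ref{prop:height} and~\ref{prop:volume} give
\[
\vol(M)\ge\exp(\epsilon n^{1.15})\ge\exp(n^{8/7})
\]
for large $n$. If all conjugates have real rank at most $r$, then $\hgt(x,y)\le r\,d(x,y)$ by \eqref{eq:schwarz}. By \eqref{eq:drift}, Proposition~\ref{prop:volume} then applies with $R=\epsilon n$ and $C_1=3r$. It gives $\vol(M)\ge\exp(\epsilon^2n^2)$.
\end{proof}

\subsection{The remaining gap}

The lattices of Emery and Stover have conjugates of real rank one and covolume $\exp((\frac12+o(1))n^2\log n)$. So the second part of Theorem~\ref{thm:rank} is sharp up to the factor $\log n$ in the exponent. By Theorem~\ref{thm:abelian}, it applies to every lattice with a boundary abelian variety isogenous to a power of an elliptic curve.

For general nonuniform lattices we do not reach the exponent $2$. The loss comes from the threshold $t=n^{0.85}$ in Proposition~\ref{prop:top}. If a bound $O(N)$ held there for $t=n^\delta$, with $0<\delta<0.85$, the rest of the proof would give covolume at least $\exp(cn^{2-\delta})$. We also do not know whether every uniform lattice in $\PU(n,1)$ is of abelian type. If so, Theorem~\ref{thm:main} holds for all lattices.

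\end{document}
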